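\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.78,hscale=0.76]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{question}[subsection]{Question}
\theoremstyle{definition}
\newtheorem{defin}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{recollection}[subsection]{Recollection}
\newtheorem{construction}[subsection]{Construction}
\newtheorem{notation}[subsection]{Notation}
\numberwithin{equation}{subsection}

\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bF}{\mathbb F}
\newcommand{\Qlbar}{\overline{\mathbb Q}_\ell}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
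\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pr}{pr}

\title{Wild isotopy and universal Lefschetz hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a general complete intersection of large degree in projective space satisfies the weak Lefschetz theorem simultaneously for all subvarieties of bounded degree and all \'etale sheaves of bounded conductor, in every cohomological degree and without any bound on the rank.
Our main tool is an isotopy theorem for wildly ramified sheaves, which replaces transversality.
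\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the order of the quantifiers in the weak Lefschetz theorem.
\medskip

Let $k$ be an algebraically closed field of characteristic $p>0$ and put $\bP=\bP^N_k$.
Let $U\subset \bP$ be smooth and locally closed of dimension $n$, and let $\cL$ be a local system on $U$.
By a theorem of Deligne \cite[Appendix]{Katz}, for a general hypersurface $Y$ the map
\[
H^i(U,\cL)\to H^i(U\cap Y,\cL)
\]
is bijective for $i<n-1$ and injective for $i=n-1$.
Here $Y$ is chosen last, after $U$ and $\cL$.
Over the complex numbers, the theorems of Goresky--MacPherson \cite{GM} and Hamm--L\^e \cite{HL} allow one to choose $Y$ after $U$ but before $\cL$.
Artin--Schreier sheaves on $\bA^2_k$ show that this is impossible in characteristic $p$.
For the monodromy of tame local systems it becomes possible again \cite{Dri,EK}.
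In the wild case, Deligne raised the following problem (see \cite{ES} and \cite[\S 1]{HT}).

\begin{question}\label{question}
Let $X\subset \bP$ be a normal projective variety of dimension $\geq 2$, let $D$ be an effective Cartier divisor and put $U=X-D$.
Fix an integer $r$ and an effective Cartier divisor $R$ supported on $D$.
Is there one hypersurface section of $U$ preserving the monodromy group of every $\Qlbar$-local system of rank $\leq r$ with log conductors bounded by $R$?
\end{question}

The case $r=1$ is due to Kerz--Saito \cite{KS} and Esnault--Srinivas \cite{ES}.
In higher rank and for finite coefficients, Hu and Teyssier \cite{HT} produced a finite list of hyperplanes such that each local system keeps its monodromy on some member of the list.
The length of the list depends on the rank and on the coefficient ring.
\medskip

We prove that $Y$ can be chosen \emph{first}: before the sheaf, its rank and its coefficients, and also before the variety that carries the sheaf.
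Only two numbers have to be fixed in advance, a degree and a conductor.

\begin{defin}\label{type}
A \emph{stratum of degree $\leq e$} is a locally closed subset $U\subset\bP$ together with a presentation $U=V(f_\bullet)-V(g_\bullet)$ by finitely many forms $f_i,g_j$ of degree $\leq e$.
A local system $\cL$ on $U$ has \emph{conductor $\leq m$} if
\[
\lc_y(\phi^*\cL)\leq m\cdot \min_j \ord_y(\phi^*g_j)
\]
for every smooth connected curve $C$, every $\phi:C\to\bP$ sending the generic point into $U$ and every closed point $y\in C$.
Given a finite partition $\Sigma$ of $\bP$ into strata, a constructible sheaf on $\bP$ has \emph{type $(\Sigma,m)$} if it is a local system of conductor $\leq m$ on every stratum.
It has \emph{type $(e,m)$} if this holds for some partition into strata of degree $\leq e$.
\end{defin}

Here $\lc_y$ is the highest logarithmic slope at $y$, so that the rank is not constrained.
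Write $V_d$ for the space of forms of degree $d$ on $\bP$.

\begin{thm}\label{main}
For $N,e\geq 1$ there is an integer $a$, depending only on $N$ and $e$, with the following property.
For every $m\geq 0$, every $1\leq c\leq N$ and every $d\geq a(m+1)$, there is a dense open subset $\Omega\subset V_d^c$ such that the zero locus $Y$ of every $s\in\Omega$ satisfies the statements below, for all primes $\ell\neq p$ and all coefficient rings.
\begin{enumerate}\itemsep=0.15cm
\item Let $n\geq c$ and let $\cF$ be any sheaf of type $(e,m)$ whose support has dimension $\leq n$.
Then the Gysin map
\[
H^{i-2c}(Y,\cF)(-c)\to H^i(\bP,\cF)
\]
is bijective for $i>n+c$ and surjective for $i=n+c$.
\item Let $U$ be any smooth stratum of degree $\leq e$ and pure dimension $n>c$, and let $\cL$ be any local system of conductor $\leq m$ on $U$.
Then
\[
H^i(U,\cL)\to H^i(U\cap Y,\cL)
\]
is bijective for $i<n-c$ and injective for $i=n-c$.
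\item If moreover $U$ is connected, then $U\cap Y$ is irreducible, and $\cL$ and $\cL|_{U\cap Y}$ have the same monodromy group.
\end{enumerate}
\end{thm}

Item (1) covers the compactly supported cohomology of arbitrarily singular open varieties.
Question \ref{question} corresponds to cohomological degree $0$ on a single variety.

\begin{cor}\label{deligne}
Question \ref{question} has a positive answer, with a hypersurface independent of $r$ and $\ell$.
The same holds with a complete intersection curve in place of the hypersurface.
\end{cor}

Over a finite field, a dense open subset need not have a rational point.
For a fixed partition we prove that almost all rational $s$ nevertheless work.

\begin{thm}\label{finite}
Let $k=\overline{\bF}_q$, let $\Sigma$ be a finite partition of $\bP$ into strata and let $1\leq c\leq N$.
There are an integer $a$ and subsets $\Omega_d\subset V_d^c(\bF_q)$, whose proportion tends to $1$ as $d\to\infty$, with the following property.
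If $s\in\Omega_d$ and $a(m+1)\leq d$, then item \emph{(1)} of Theorem \ref{main} holds for all sheaves of type $(\Sigma,m)$, and items \emph{(2)} and \emph{(3)} hold for the strata $U$ of $\Sigma$.
\end{thm}

For constant sheaves, the irreducibility statement of Theorem \ref{main} is Benoist's Bertini theorem in families \cite{Ben}, and that of Theorem \ref{finite} is due to Charles and Poonen \cite{CP}.
Our theorems extend these to all cohomological degrees and to all sheaves of bounded conductor at once.

\begin{rem}
Neither bound can be dropped, and linear growth in $m$ is optimal.
Indeed, let $N\geq 2$, let $s\in V_d$ be general and put $f=s/X_0^d$.
The Artin--Schreier sheaf $\cL_\psi(f)$ on $\bA^N$ has type $(1,d)$, and a non-trivial Kummer sheaf of $1+f$ has type $(d+1,0)$.
Both are non-constant and become constant on $Y$.
On the other hand, our proof gives no explicit value for $a$.
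It also leaves open whether Theorem \ref{finite} holds for all partitions of bounded degree at once.
\end{rem}

The hyperplanes of \cite{HT} are chosen transversal to a singular support.
No single hypersurface can be transversal to all the sheaves considered here.
For instance, a plane curve $Y$ meets the line at infinity at some point $P$.
If $\lambda$ is a linear form on $\bA^2$ whose level lines pass through $P$, the singular support of the extension by zero of $\cL_\psi(\lambda)$ contains the whole cotangent space at $P$.
Likewise, $Y$ is always tangent to some of the varieties in Theorem \ref{main}.

We therefore keep these tangencies and move $Y$ away from them only.
A conductor bound gives a lower bound, independent of the rank, for the radius of convergence of Taylor series on the cover trivializing $\cL$ (Proposition \ref{taylor}).
It follows that a deformation of $Y$ which is trivial to high order along the boundary and at the tangency points does not change the cohomology of $\cL$ on $Y$ (Theorem \ref{isotopy}).
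If $d$ is large compared with the total multiplicity of the tangencies, these deformations form a very ample linear system on the remaining open set.
Deligne's theorem applies to a general member of this system, which depends on $\cL$, and the conclusion is transported back to $Y$.
Finally, the total multiplicity of the tangencies is bounded independently of $d$ (Propositions \ref{generic} and \ref{sieve}).

Several ideas come from elsewhere.
That bounded ramification means invariance under small displacements underlies the theory of Abbes and Saito (see \cite{Sai09}); compare also Kisin's local constancy theorem \cite{Kisin}.
Lemma \ref{tougeron} and the infinite codimension argument in Proposition \ref{generic} go back to Tougeron \cite{Tou}.
Proposition \ref{sieve} uses Poonen's sieve \cite{Poo}.
For constant coefficients, Lefschetz theorems for non-generic pencils were studied by Tib\u ar \cite{Tib}, and the principle that hypersurfaces with few singularities have no defect is discussed in \cite{Lin}.

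\subsection*{Linear overview}
Section 2 decomposes partitions into cells and defines tangency numbers.
Section 3 proves the estimate on Taylor series, and section 4 deduces the isotopy theorem.
Section 5 proves the Lefschetz theorem under a bound on the tangency numbers.
Section 6 establishes this bound and concludes.

\begin{notation}
The following conventions are in force throughout.
\begin{itemize}\itemsep=0.1cm
\item A coefficient ring $\Lambda$ is either $\Qlbar$ or a finite local ring of residue characteristic $\ell$, where $\ell\neq p$.
\item For a local system $\cL$ near a point $y$ of a smooth curve, possibly ramified at $y$, the number $\lc_y(\cL)$ is the least $r\geq 0$ such that the upper ramification groups of index $>r$ act trivially.
\item The numbers $e,m,c,d$ are integers. For $s=(s_1,\dots,s_c)\in V_d^c$, we denote by $Y_s$ its zero scheme.
\item A \emph{chart} is one of the $N+1$ standard affine open subsets $\bA=\Spec k[u_1,\dots,u_N]$ of $\bP$. On a chart, forms are identified with polynomials.
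\item The symbol $j_!$ denotes extension by zero from a locally closed subset.
\end{itemize}
\end{notation}

\section{Cells and tangency numbers}

In this section, \emph{bounded} means bounded in terms of $N$ and $e$ only.

\begin{recollection}[{\cite[\S 2]{DS}}]\label{bounds}
Given $r$ and $e$, there is an integer $b$ with the following property.
For every field $K$ and every ideal $I\subset K[X_1,\dots,X_r]$ generated in degree $\leq e$, the ideal $I$ has at most $b$ minimal primes, they are generated in degree $\leq b$, and $(\sqrt I)^b\subset I$.
\end{recollection}

\begin{defin}\label{cell}
A \emph{cell of complexity $\leq e$} is a non-empty subset $S=Z-V(t)$, where $Z\subset\bP$ is an integral closed subscheme of degree $\leq e$ and $t$ is a form of degree $\leq e$, endowed with the following data.
Put $n=\dim Z$.
For every chart $\bA$ meeting $Z$ we are given a linear map $x=(x_1,\dots,x_n):\bA\to\bA^n$ such that
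\begin{enumerate}
\item $x$ is finite on $Z\cap\bA$ and \'etale on $S\cap \bA$;
\item the ideal of $Z\cap\bA$ is generated in degree $\leq e$;
\item the functions $t\,\partial u_l/\partial x_i$ on $S\cap\bA$ are restrictions of polynomials $P_{il}$ of degree $\leq e$.
\end{enumerate}
A local system $\cL$ on $S$ has \emph{conductor $\leq m$} if $\lc_y(\phi^*\cL)\leq m\ord_y(\phi^*t)$ for all $\phi:C\to \bP$ and $y\in C$ as in Definition \ref{type}, with $S$ in place of $U$.
\end{defin}

\begin{lem}\label{decomposition}
Let $\Sigma$ be a finite partition of $\bP$ into strata of degree $\leq e$.
There are closed subsets $\emptyset=X_{-1}\subset X_0\subset\dots\subset X_N=\bP$ such that the connected components of $X_n-X_{n-1}$ are cells $S=Z-V(t)$ of dimension $n$ and bounded complexity.
Each of them lies in a stratum $V(f_\bullet)-V(g_\bullet)$ of $\Sigma$, and $t$ is divisible by one of the $g_j$.
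In particular, a sheaf of type $(\Sigma,m)$ is a local system of conductor $\leq m$ on each of these cells.
\end{lem}

\begin{proof}
Assume that $X_n$ is constructed, has dimension $\leq n$ and is cut out by forms of bounded degree.
By Recollection \ref{bounds}, it has a bounded number of irreducible components and their ideals are generated in bounded degree.
Their degrees are bounded by B\'ezout's theorem.
Let $Z$ be a component of dimension $n$.

On a chart meeting $Z$, choose general linear coordinates $x_1,\dots,x_N$.
Then $(x_1,\dots,x_n)$ is finite and generically \'etale on $Z\cap \bA$.
Hence there are generators $F_1,\dots,F_{N-n}$ of bounded degree in the ideal of $Z\cap\bA$ such that $\Delta=\det(\partial F_i/\partial x_l)_{l>n}$ does not vanish identically on $Z$.
Where $\Delta\neq 0$, the scheme $Z$ is a connected component of $V(F_\bullet)$ and is \'etale over $\bA^n$.
By Cramer's rule, the $\Delta\,\partial u_l/\partial x_i$ are given by polynomials of bounded degree.

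The generic point of $Z$ lies in a stratum $V(f_\bullet)-V(g_\bullet)$.
Thus $Z\subset V(f_\bullet)$, and some $g_j$ does not vanish identically on $Z$.
For every other component of $X_n$, pick a form of bounded degree vanishing on it and not on $Z$.
Let $t$ be the product of these forms, of $g_j$ and of the homogenizations of the $\Delta$ for the various charts.
Then $Z-V(t)$ is a cell with the required properties, and it is open in $X_n$.
Let $X_{n-1}$ be the union of the $Z\cap V(t)$ and of the components of $X_n$ of dimension $<n$.
It is again cut out by forms of bounded degree.
\end{proof}

For every $\Sigma$ we fix such a filtration and speak of the \emph{cells of $\Sigma$}.

\begin{defin}
For a chart $\bA$, put $J=\bA\times\bA^c\times\bA^{cN}$, with coordinates $(u_l,y_j,y_{jl})$.
A $c$-tuple $s$ of polynomials has a $1$-jet
\[
j^1s=(u_l,\ s_j,\ \partial s_j/\partial u_l):\bA\to J .
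\]
An ideal $\cJ\subset\cO(J)$ is \emph{thin} if its zero locus has codimension $>N$.
We put
\[
\lambda(s,\cJ)=\dim_k k[u]/(j^1s)^*\cJ\ \in\mathbb N\cup\{\infty\}.
\]
\end{defin}

Let $S=Z-V(t)$ be a cell and let $\bA$ be a chart meeting $Z$.
We denote by $\fa(s)\subset\cO(Z\cap\bA)$ the ideal generated by $s_1,\dots,s_c$ and by the $c\times c$ minors of the matrix $(t\,\partial s_j/\partial x_i)$.
There are no such minors when $\dim S<c$.

\begin{lem}\label{thin}
There is an integer $b=b(N,e)$ such that for every cell of complexity $\leq e$ and every chart meeting it, there is a thin ideal $\cJ$, generated in degree $\leq b$, satisfying
\[
t^b\cdot (j^1s)^*\cJ\cdot\cO(Z\cap \bA)\subset\fa(s)
\]
for every $d$ and every $s\in V_d^c$.
\end{lem}

\begin{proof}
Let $\cA\subset\cO(J)$ be generated by the ideal of $Z\cap\bA$, the $y_j$ and the $c\times c$ minors of $(\sum_l P_{il}y_{jl})_{i,j}$.
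By the chain rule, $(j^1s)^*\cA$ generates $\fa(s)$ on $Z\cap\bA$.
At a point of $S$ the matrix $(P_{il})$ has rank $n=\dim S$.
Hence $V(\cA)-V(t)$ has codimension
\[
(N-n)+c+(n-c+1)=N+1\ \text{ if } n\geq c,\qquad (N-n)+c>N\ \text{ if } n<c .
\]
Let $\mathcal P$ be the product of the minimal primes of $\cA$ not containing $t$.
It is thin, and $t\mathcal P\subset\sqrt{\cA}$.
By Recollection \ref{bounds}, we can take for $\cJ$ a bounded power of $\mathcal P$.
\end{proof}

\begin{defin}
For every cell $S$ and every chart meeting it, fix an ideal $\cJ$ as in Lemma \ref{thin}.
The \emph{tangency number} $\nu_S(s)$ is the sum of the $\lambda(s,\cJ)$ over these charts.
\end{defin}

\begin{rem}\label{transversal}
If $\nu_S(s)<\infty$, then $\fa(s)$ is the unit ideal on $S$ away from a finite set.
Thus $ds_1,\dots,ds_c$ are linearly independent on $S$ at all but finitely many points of $S\cap Y_s$.
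In particular $\dim (S\cap Y_s)\leq\max(\dim S-c,0)$.
\end{rem}

\section{Conductors and Taylor series}

\subsection{Setting}\label{setting}
Let $S=Z-V(t)$ be a cell of complexity $\leq e$ and dimension $n\geq 1$.
Let $\Lambda$ be finite and let $\cL$ be a local system of conductor $\leq m$ on $S$, with monodromy group $G$.
Fix a chart $\bA$ meeting $Z$, and let $S'\to S\cap\bA$ be the connected $G$-torsor trivializing $\cL$.
Let $R$ be the normalization of $\cO(Z\cap\bA)$ and let $B$ be the integral closure of $R$ in $\cO(S')$.
Then $B$ is a normal domain, finite over $k[x_1,\dots,x_n]$, with $B[1/t]=\cO(S')$ and $B^G=R$.

Since $S'$ is \'etale over $\bA^n$, there is a unique morphism of $k$-algebras
\[
\cO(S')\to\cO(S')[[\zeta_1,\dots,\zeta_n]],\qquad f\mapsto\sum_\alpha(\partial^{[\alpha]}f)\,\zeta^\alpha
\]
which is the identity modulo $(\zeta)$ and sends $x_i$ to $x_i+\zeta_i$.
By uniqueness, the Hasse derivatives $\partial^{[\alpha]}=\prod_i\partial_i^{[\alpha_i]}$ commute with $G$.

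\begin{prop}\label{taylor}
In the setting of \ref{setting}, put $M=2(m+e^2+2)$.
Then
\[
t^{M|\alpha|}\,\partial^{[\alpha]}B\subset tB\qquad\text{for every }\alpha\neq 0 .
\]
\end{prop}

\begin{proof}
The statement is invariant under linear changes of $x_1,\dots,x_n$.
The image of $Z\cap\bA\cap V(t)$ is a proper closed subset of $\bA^n$.
We may thus assume that it contains no line parallel to a coordinate axis.
Put $M_0=M-2$.
We first prove
\begin{equation}\label{onevariable}
t^{M_0r}\,\partial_1^{[r]}B\subset B\qquad\text{for every } r\geq 0 .
\end{equation}

Let $f\in B$ and suppose that $\beta=t^{M_0r}\partial_1^{[r]}f\in B[1/t]$ does not lie in $B$.
Since $B$ is normal, $\beta$ has a pole along a component of $V(t)$.
So there is a closed point $P\in\Spec B$ with $t(P)=0$ at which $1/\beta$ is regular and vanishes.
Let $L$ be the line through $x(P)$ parallel to the first axis, and let $C'$ be an irreducible component through $P$ of its inverse image in $\Spec B$.
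It is finite over $L$, and has dimension $\geq 1$ by Krull's theorem.
Hence $C'$ is a curve mapping onto $L$, and $t$ does not vanish identically on $C'$.

Let $C$ be the image of $C'$ in $Z$.
Let $y'$ be a point above $P$ in the normalization of $C'$ and let $y$ be its image in the normalization of $C$.
Let $K'/K$ be the corresponding extension of complete fields, and let $v$ be the valuation of $K'$ extending $\ord_y$.
Then $v(t)\geq 1$ and $v(\beta)<0$.

The Galois group $I$ of $K'/K$ acts faithfully on $\cL$, so that $I^w=1$ for $w>m\,v(t)$.
By Hilbert's formula \cite[IV, \S\S 1 and 3]{Serre}, the different satisfies
\[
v(\mathfrak D_{K'/K})=\int_{-1}^\infty\bigl(1-|I^w|^{-1}\bigr)\,dw\leq m\,v(t)+1 .
\]
The curve $C$ is a component of a linear section of $Z$, so that it has degree $\leq e$.
Its geometric genus is thus $\leq (e-1)(e-2)/2$, and $x_1$ is a separating function of degree $\leq e$ on it.
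The Riemann--Hurwitz formula gives $\ord_y(dx_1)\leq e^2$.
Write $\cO_{K'}=k[[\pi]]$ and $x_1=\chi(\pi)$, and put $\delta=\chi'(\pi)$.
We obtain
\[
2v(\delta)=2v(\mathfrak D_{K'/K})+2\ord_y(dx_1)\leq M_0\,v(t).
\]

In $\cO_{K'}[[\eta]]$ we have $\chi(\pi+\delta\eta)=x_1+\delta^2(\eta+\eta^2\cdot\ast)$, where $\ast$ has coefficients in $\cO_{K'}$.
Inverting this series, we find $\eta\in\cO_{K'}[[\zeta/\delta^2]]$ without constant term such that $\chi(\pi+\delta\eta)=x_1+\zeta$.
The substitution $\pi\mapsto\pi+\delta\eta$ defines a morphism $K'\to K'[[\zeta]]$ which sends $\cO_{K'}$ into $\cO_{K'}[[\zeta/\delta^2]]$.
It sends $x_1$ to $x_1+\zeta$ and fixes $x_2,\dots,x_n$, which are constant on $C'$.
By \'etaleness, its composition with $\cO(S')\to K'$ is $f\mapsto\sum_r(\partial_1^{[r]}f)\zeta^r$.
Therefore
\[
v(\partial_1^{[r]}f)\geq-2r\,v(\delta)\geq-M_0r\,v(t),
\]
which contradicts $v(\beta)<0$.
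This proves \eqref{onevariable}, and the same holds for the other variables.

By \eqref{onevariable}, the ring morphism $f\mapsto\sum_r t^{(M_0+1)r}(\partial_i^{[r]}f)\zeta^r$ sends $B$ into $B[[\zeta]]$ and sends $t$ to $t$ times a unit of $B[[\zeta]]$.
Hence it sends $t^{-h}B$ into $t^{-h}B[[\zeta]]$ for every $h\geq 0$.
That is,
\[
\partial_i^{[r]}(t^{-h}B)\subset t^{-h-(M_0+1)r}B .
\]
Composing these inclusions gives $\partial^{[\alpha]}B\subset t^{-(M-1)|\alpha|}B$, and the proposition follows.
\end{proof}

\section{The wild isotopy theorem}

\begin{construction}\label{gysin}
View $s\in V_d^c$ as a section of the vector bundle $\cO(d)^{\oplus c}$.
Let $\jmath$ be the inclusion of the complement of the zero section, and put $\cC_s=s^*R\jmath_*\Lambda$.
The Thom class gives a distinguished triangle
\begin{equation}\label{triangle}
\Lambda_{Y_s}(-c)[-2c]\to\Lambda_\bP\to\cC_s ,
\end{equation}
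whose formation commutes with base change when $s$ varies in a family.
Tensoring the first arrow with a sheaf $\cF$ defines the Gysin map of Theorem \ref{main}.
We put
\[
H^i(s;\cF)=H^i(\bP,\cF\otimes^L\cC_s).
\]
The conclusion of Theorem \ref{main}-(1) is equivalent to the vanishing of $H^i(s;\cF)$ for all $i\geq n+c$.
Note that $H^i(s;\cF)=0$ for $i\geq 2c$ if $\cF$ has finite support.
\end{construction}

We recall Tougeron's implicit function theorem \cite{Tou}, with its proof.

\begin{lem}\label{tougeron}
Let $(A,\fm)$ be a complete noetherian local ring and let $\fb$ and $\fc\subset\fm$ be ideals.
Let $E\in A[[\eta_1,\dots,\eta_r]]^c$, with linear part $E_1:A^r\to A^c$.
Assume that $\fb A^c\subset E_1(A^r)$ and $E(0)\in\fc\fb^2A^c$.
Then $E$ has a zero in $\fc A^r$.
\end{lem}

\begin{proof}
Choose generators $b_i$ of $\fb$ and matrices $N_i$ with $E_1N_i=b_i\cdot\mathrm{id}$.
Substitute $\eta=\sum_ib_i\eta^{(i)}$, where the $\eta^{(i)}$ are new vectors of variables.
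Then $E-E_1=\sum_{i,j}b_ib_jQ_{ij}$, where $Q_{ij}$ is a vector of power series with constant term in $\fc A^c$ and no linear term.
Hence
\[
E=E_1\Bigl(\sum_ib_i\bigl(\eta^{(i)}+\sum_jN_jQ_{ij}\bigr)\Bigr).
\]
The system $\eta^{(i)}=-\sum_jN_jQ_{ij}$ has a solution with entries in $\fc$ by successive approximation.
\end{proof}

\begin{thm}\label{isotopy}
Let $S=Z-V(t)$ be a cell of complexity $\leq e$ and dimension $n\geq 1$, and put $M=2(m+e^2+2)$.
Let $s\in V_d^c$, and let $W\subset V_d$ be a subspace whose elements restrict to elements of $(t^{cM}\fa(s))^2$ on every chart meeting $Z$.
Put $T=s+W^c$.
Then, for every finite $\Lambda$ and every local system $\cL$ of conductor $\leq m$ on $S$, there is an open neighbourhood $T^\circ$ of $s$ in $T$ such that
\[
H^i(s';j_!\cL)\simeq H^i(s;j_!\cL)
\]
for every $s'\in T^\circ(k)$ and every $i$.
\end{thm}

\begin{proof}
Let $\widetilde Z\to Z$ be the normalization.
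It is an isomorphism above $S$, so that we may compute these groups on $\widetilde Z$.
Let $\tau$ be a system of affine coordinates on $T$ centred at $s$, and let $\mathbf s$ be the universal element of $T$.
Let $\cY\subset\widetilde Z\times T$ be its zero scheme, and let $\pr$ and $\pi$ be the projections to $\widetilde Z$ and $T$.
Put $\cG=\pr^*j_!\cL\otimes\Lambda_\cY$.

We claim that for every closed point $z\in\widetilde Z$, the map $\pi$ is universally locally acyclic with respect to $\cG$ in a neighbourhood of $(z,s)$.
Let us see that this suffices.
Since $\pi$ is proper, it is then universally locally acyclic with respect to $\cG$ above a neighbourhood $T^\circ$ of $s$.
The $R^i\pi_*\cG$ are thus locally constant on $T^\circ$ \cite[Th.\ finitude, Appendice]{SGA}.
By \eqref{triangle}, so are the $R^i\pi_*(\pr^*j_!\cL\otimes^L\cC_{\mathbf s})$.
Their stalks are the $H^i(s';j_!\cL)$ by proper base change, and $T^\circ$ is connected.

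To prove the claim, choose a chart containing the image of $z$ and use the notation of \ref{setting}.
By Proposition \ref{taylor}, the formula
\[
\cT(f)=\sum_\alpha t^{M|\alpha|}(\partial^{[\alpha]}f)\,\xi^\alpha
\]
defines a $G$-equivariant morphism of $k$-algebras $\cT:B\to B[[\xi_1,\dots,\xi_n]]$.
It sends $R$ into $R[[\xi]]$, and $\cT(t)\in t(1+(\xi)R[[\xi]])$.
Let $A$ be the henselization of $\widetilde Z\times T$ at $(z,s)$, let $\widehat A$ be its completion and let $\iota:R\to A$ be the natural map.
For a $c\times c$ matrix $w$ of variables, consider
\[
E(\xi,w)=(1+w)\,\cT(s)-\mathbf s\ \in\widehat A[[\xi,w]]^c .
\]
Its linear part is $(\xi,w)\mapsto\sum_it^M(\partial s/\partial x_i)\,\xi_i+ws$.
The cokernel of this map is killed by the $s_j$, and by the $c\times c$ minors of $(t^M\partial s_j/\partial x_i)$ in virtue of Cramer's rule.
It is thus killed by $\fb=t^{cM}\fa(s)\widehat A$.
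By the assumption on $W$, we have $E(0)=s-\mathbf s\in(\tau)\fb^2\widehat A^c$.
By Lemma \ref{tougeron}, the series $E$ has a zero $(\xi,w)$ with entries in $(\tau)\widehat A$.

Evaluating $\cT$ at this $\xi$ gives morphisms of $k$-algebras
\[
\varphi:R\to\widehat A\qquad\text{and}\qquad\psi:B\to B\otimes_{R,\iota}\widehat A
\]
with the following properties:
\begin{enumerate}
\item $\varphi\equiv\iota$ modulo $(\tau)$;
\item $\varphi(t)=\varepsilon\,\iota(t)$ for a unit $\varepsilon$, and $\mathbf s=g\,\varphi(s)$ for an invertible matrix $g$;
\item $\psi$ is $G$-equivariant and extends $\varphi$.
\end{enumerate}
Data $(\varphi,\psi,\varepsilon,g)$ satisfying (1)--(3) form a functor locally of finite presentation on $A$-algebras.
By Artin's approximation theorem \cite[Theorem 1.12]{Artin}, they exist with $A$ in place of $\widehat A$.

By (1), the morphism $\varphi$ and the identity on $\tau$ induce a local endomorphism of $\widehat A$ which is surjective on the cotangent space.
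This endomorphism is therefore surjective, hence bijective.
Spreading out, we get an \'etale neighbourhood $\iota:\mathcal N\to\widetilde Z\times T$ of $(z,s)$ and a second \'etale $T$-morphism $\Phi:\mathcal N\to\widetilde Z\times T$.
By (2), we may assume
\[
\iota^{-1}(S\times T)=\Phi^{-1}(S\times T)\qquad\text{and}\qquad\iota^{-1}(\cY)=\Phi^{-1}\bigl((\widetilde Z\times_\bP Y_s)\times T\bigr).
\]
Over the first of these sets, (3) gives a morphism between the two pullbacks of the $G$-torsor $S'$, which is necessarily an isomorphism.
Hence
\[
\iota^*\cG\simeq\Phi^*\pr^*(j_!\cL\otimes\Lambda_{Y_s}).
\]
The map $\pi$ is universally locally acyclic with respect to every sheaf pulled back from $\widetilde Z$ \cite[Th.\ finitude, 2.16]{SGA}.
Since $\iota$ and $\Phi$ are \'etale over $T$, the claim follows.
\end{proof}

\section{The Lefschetz theorem for few tangencies}

The next lemma is a form of Deligne's weak Lefschetz theorem \cite[Appendix]{Katz}.

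\begin{lem}\label{weak}
Let $\Lambda$ be a finite field.
Let $S\subset\bP$ be locally closed of dimension $\leq n$ and let $\cG$ be a constructible sheaf on $S$.
Let $W\subset V_d$ be a subspace defining an immersion of $S$ into a projective space, and let $s\in V_d^c$.
Then the set of $s'\in s+W^c$ such that $H^i(s';j_!\cG)=0$ for all $i\geq n+c$ is dense.
\end{lem}

\begin{proof}
Assume first that $c=1$.
Let $\phi:S\to\bP'$ be the immersion defined by $W+ks$.
A general $s'\in s+W$ defines a general hyperplane $\imath:H\to\bP'$, with complement $h:\bP'-H\to\bP'$.
The singular support of $\phi_!\cG$ has dimension $\leq\dim\bP'$ \cite[Theorem 1.3]{Bei}, so that $\imath$ is transversal to it.
By \cite[Proposition 8.13]{Sai17}, the map $\imath^*\phi_!\cG(-1)[-2]\to R\imath^!\phi_!\cG$ is then an isomorphism.
Equivalently, $\phi_!\cG\otimes Rh_*\Lambda\simeq Rh_*h^*\phi_!\cG$.
Since $\phi^*Rh_*\Lambda\simeq\cC_{s'}|_S$, we get
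\[
H^i(s';j_!\cG)\simeq H^i(\bP'-H,\phi_!\cG).
\]
This vanishes for $i>n$ by Artin's vanishing theorem \cite[XIV, 3.1]{SGA4}.

For $c>1$ we argue by induction.
Write $s'=(s'_1,s'')$.
Thom classes are multiplicative, so that there is a distinguished triangle
\[
\Lambda_{Y_{s'_1}}\otimes\cC_{s''}(-1)[-2]\to\cC_{s'}\to\cC_{s'_1}.
\]
For general $s'_1$, the third term contributes nothing in degrees $>n$, and $S\cap Y_{s'_1}$ has dimension $\leq n-1$.
For each such $s'_1$ and a dense set of $s''$, the first term contributes nothing in degrees $i$ with $i-2\geq(n-1)+(c-1)$.
\end{proof}

\begin{prop}\label{onecell}
There is an integer $a_1=a_1(N,e)$ with the following property.
Let $S$ be a cell of complexity $\leq e$ and dimension $n$, and let $s\in V_d^c$ satisfy
\[
d\geq a_1(m+1)+2\nu_S(s).
\]
Then $H^i(s;j_!\cL)=0$ for every local system $\cL$ of conductor $\leq m$ on $S$ and every $i\geq\max(n,c)+c$.
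\end{prop}

\begin{proof}
If $n<c$, then $S\cap Y_s$ is finite by Remark \ref{transversal}, and $H^i_c(S,\cL)=0$ for $i>2n$.
The statement follows from \eqref{triangle}.
Assume now that $n\geq c$.

The conductor bound passes to lattices and to subquotients.
If $\Lambda$ is finite, filter $\cL$ by the powers of the maximal ideal of $\Lambda$.
If $\Lambda=\Qlbar$, choose a lattice over a finite extension of $\mathbb Z_\ell$ and apply Nakayama's lemma to its cohomology.
In both cases we are reduced to the case where $\Lambda$ is a finite field.

Let $F\subset\bP$ be the union of the supports of the algebras $k[u]/(j^1s)^*\cJ$ defining $\nu_S(s)$.
It is finite.
For $P\in F$, let $\nu_P$ be the largest of their lengths at $P$, and put $\nu=\sum_P\nu_P\leq\nu_S(s)$.
Let $\Theta\subset V_\nu$ be the set of forms vanishing to order $\geq\nu_P$ at every $P\in F$.
Products of linear forms show that $\Theta$ has no base point outside $F$.
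On every chart meeting $Z$, each $\theta\in\Theta$ lies in $(j^1s)^*\cJ$, so that $t^b\theta\in\fa(s)$ by Lemma \ref{thin}.

Put $M=2(m+e^2+2)$ and $d'=d-2(cM+b)\deg t-2\nu$.
With
\[
a_1=2e\bigl(2N(e^2+2)+b\bigr)+1,
\]
our assumption gives $d'\geq 1$.
Let $W\subset V_d$ be spanned by the forms
\[
(t^{cM+b}\theta)^2\,h,\qquad\theta\in\Theta,\ h\in V_{d'} .
\]
Then $W$ satisfies the assumption of Theorem \ref{isotopy}, which provides an open subset $T^\circ\subset s+W^c$.
On $S-F$, the system $W$ is the product of a base point free system and a very ample one, so that it defines an immersion.
By Lemma \ref{weak}, there is $s'\in T^\circ(k)$ such that $H^i(s';j_!(\cL|_{S-F}))=0$ for $i\geq n+c$.
The finite set $S\cap F$ contributes nothing in degrees $\geq 2c$, and $n+c\geq 2c$.
Hence, for $i\geq n+c$, we have
\[
H^i(s;j_!\cL)\simeq H^i(s';j_!\cL)=0.\qedhere
\]
\end{proof}

\begin{thm}\label{criterion}
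There is an integer $a_2=a_2(N,e)$ with the following property.
Let $\Sigma$ be a finite partition of $\bP$ into strata of degree $\leq e$, and let $s\in V_d^c$ satisfy
\[
d\geq a_2(m+1)+2\nu_S(s)\qquad\text{for every cell $S$ of $\Sigma$.}
\]
Then Theorem \ref{main}-\emph{(1)} holds for $Y=Y_s$ and all sheaves of type $(\Sigma,m)$, and Theorem \ref{main}-\emph{(2),(3)} hold for $Y$ and the strata of $\Sigma$.
\end{thm}

\begin{proof}
Let $e'$ bound the complexity of the cells in Lemma \ref{decomposition}, and put $a_2=a_1(N,e')$.
A sheaf $\cF$ as in (1) is an iterated extension of the sheaves $j_!(\cF|_S)$, where $S$ runs over the cells of $\Sigma$ of dimension $\leq n$.
Thus (1) follows from Proposition \ref{onecell}.

Item (2) says that $H^i(U,U\cap Y;\cL)=0$ for $i\leq n-c$.
By d\'evissage we may assume that $\Lambda$ is a field.
By Remark \ref{transversal}, there is a finite set $F\subset U\cap Y$ such that $U^\circ\cap Y$ is smooth of codimension $c$ in $U^\circ=U-F$.
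Apply (1) to $j_!\cL^\vee$.
Since $n+c-1\geq 2c$, we may remove $F$ and get
\[
H^i(s;j_!(\cL^\vee|_{U^\circ}))=0\qquad\text{for } i\geq n+c .
\]
By Poincar\'e duality, $H^i(U^\circ,\cL)\to H^i(U^\circ\cap Y,\cL)$ is bijective for $i<n-c$ and injective for $i=n-c$.
By purity, $H^i(U,\cL)=H^i(U^\circ,\cL)$ for $i\leq 2n-2$.
Hence the composition
\begin{equation}\label{composition}
H^i(U,\cL)\to H^i(U\cap Y,\cL)\to H^i(U^\circ\cap Y,\cL)
\end{equation}
is bijective for $i<n-c$ and injective for $i=n-c$.
Since $U\cap Y$ is locally cut out by $c$ equations in $U$, the complex $\cL|_{U\cap Y}[n-c]$ lies in perverse degrees $\geq 0$ \cite[4.1.10]{BBD}.
Thus $H^i_F(U\cap Y,\cL)=0$ for $i<n-c$, and the second arrow of \eqref{composition} is injective in this range.
This proves (2).

For (3), let $G$ be a finite quotient of the monodromy group of $\cL$, and let $\rho:U'\to U$ be the corresponding connected $G$-torsor.
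The local system $\rho_*\bF_\ell$ has conductor $\leq m$.
The bijectivity of \eqref{composition} for this sheaf and $i=0$ says that $\rho^{-1}(U^\circ\cap Y)$ is connected.
Taking $G=1$ shows that the smooth scheme $U^\circ\cap Y$ is irreducible.
It is dense in $U\cap Y$, whose components have dimension $\geq n-c\geq 1$.
For general $G$, we see that $\pi_1(U\cap Y)\to G$ is onto.
Monodromy groups are profinite, so that (3) follows.
\end{proof}

\section{Boundedness of tangency numbers}

\begin{prop}\label{generic}
Given $N$, $c$ and $b$, there are integers $\nu$ and $d_0$, independent of $k$, with the following property.
Fix a chart.
For every $d\geq d_0$, there is a dense open subset of $V_d^c$ whose elements $s$ satisfy $\lambda(s,\cJ)\leq\nu$ for every thin ideal $\cJ$ generated in degree $\leq b$.
\end{prop}

\begin{proof}
Listing generators parametrizes the ideals generated in degree $\leq b$ by an affine space $\bA^\rho$.
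The thin ones, denoted by $\cJ_h$, correspond to a constructible subset $H\subset\bA^\rho$.
Put $r=c(N+1)$, so that $\dim V(\cJ_h)\leq r-1$ for $h\in H$.
We bound first the number of zeros of $(j^1s)^*\cJ_h$ and then their multiplicities.

Put $\kappa=\rho+1$.
For $d\geq 2\kappa$, the $1$-jets of $s$ at $\kappa$ distinct points can be prescribed arbitrarily.
Hence the set of $(h,P_1,\dots,P_\kappa,s)$ with $h\in H$, distinct $P_i$ and $j^1s(P_i)\in V(\cJ_h)$ has dimension at most
\[
\rho+\kappa(r-1)+(\dim V_d^c-\kappa r)<\dim V_d^c .
\]
So for general $s$, each of the ideals $(j^1s)^*\cJ_h$ has at most $\rho$ zeros.

For the multiplicities, we split $H$ into finitely many varieties and treat each of them separately.
By Nakayama's lemma, an ideal $I$ of a noetherian local ring has colength $\geq\mu$ if and only if $I+\fm^\mu$ does.
Hence, whether $(j^1\sigma)^*\cJ_h$ has colength $\geq\mu$ at $P$ depends only on $\sigma$ modulo $\fm_P^{\mu+1}$.
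Let $\mathbb J_\mu$ be the vector bundle over $H\times\bA$ formed by the triples $(h,P,\sigma)$ with $\sigma\in(\cO_P/\fm_P^{\mu+1})^c$.
The above condition defines a closed subset $E_\mu\subset\mathbb J_\mu$.
For $\mu'\geq\mu$, the set $E_{\mu'}$ lies in the inverse image of $E_\mu$.
We claim that the codimension of $E_\mu$ tends to infinity.

Pick a point $(h,P,\sigma)$ in an irreducible component $E$ of $E_\mu$, and represent $\sigma$ by polynomials.
Let $Q$ be the space of $c$-tuples of polynomials of degree $\leq\mu+2$ lying in $\fm_P^{\mu+1}$.
It maps onto the space of $1$-jets at every $P'\neq P$.
Since $\cJ_h$ is thin, the pairs $(P',q)$ with $P'\neq P$ and $j^1(\sigma+q)(P')\in V(\cJ_h)$ form a set of dimension $<\dim Q$.
So there is $q\in Q$ such that $(j^1(\sigma+q))^*\cJ_h$ has finite colength.
Therefore, for $\mu'$ large, the closed set $E_{\mu'}$ does not contain the inverse image of $E$ in $\mathbb J_{\mu'}$, which is irreducible.
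Doing this for each of the finitely many components $E$ shows that the codimension increases, and proves the claim.

Choose $\mu$ such that
\begin{equation}\label{dimension}
\dim E_\mu<\dim_k(\cO_P/\fm_P^{\mu+1})^c .
\end{equation}
For $d\geq\mu$, the map $H\times\bA\times V_d^c\to\mathbb J_\mu$ is a surjection of vector bundles.
Hence the inverse image of $E_\mu$ has dimension $<\dim V_d^c$.
For general $s$, all the multiplicities are thus $<\mu$, and we can take $\nu=\rho\mu$.

Finally, \eqref{dimension} for the whole of $H$ is a first-order property of the algebraically closed field $k$.
The argument above also applies in characteristic $0$, and a value of $\mu$ valid there is valid in all but finitely many characteristics.
So $\nu$ and $d_0$ can be chosen independently of $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{decomposition} and \ref{thin}, the thin ideals attached to the cells of all partitions into strata of degree $\leq e$ are generated in a degree bounded in terms of $N$ and $e$.
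Apply Proposition \ref{generic} on each chart.
We get integers $\nu$ and $d_0$ depending only on $N$ and $e$, and for $d\geq d_0$ a dense open subset $\Omega\subset V_d^c$, such that $\nu_S(s)\leq\nu$ for every $s\in\Omega$ and every such cell $S$.
Put $a=a_2+2\nu+d_0$.
If $d\geq a(m+1)$, Theorem \ref{criterion} applies to every $s\in\Omega$ and every partition into strata of degree $\leq e$.
To conclude, observe that a stratum $U=V(f_\bullet)-V(g_\bullet)$ of degree $\leq e$ belongs to the partition $\{\bP-V(f_\bullet),\ U,\ V(f_\bullet,g_\bullet)\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{deligne}]
Put $n=\dim X$ and let $1\leq c\leq n-1$.
Write the smooth locus of $U$ as a stratum $U_{\mathrm{sm}}=V(f_\bullet)-V(g_\bullet)$ with $V(f_\bullet)=X$.
Some power $\mathcal I^m$ of the ideal sheaf $\mathcal I\subset\cO_X$ generated by the $g_j$ lies in $\cO_X(-R)$.
The bound by $R$ means that $\lc_y(\phi^*\cL)\leq\ord_y(\phi^*R)$ along all curves.
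Hence it implies that $\cL|_{U_{\mathrm{sm}}}$ has conductor $\leq m$.
Take $Y$ as in the proof of Theorem \ref{main}.
By Remark \ref{transversal}, it meets $X-U_{\mathrm{sm}}$ in dimension $<n-c$, so that $U_{\mathrm{sm}}\cap Y$ is dense in $U\cap Y$.
Since $U$ is normal, $\pi_1(U_{\mathrm{sm}})\to\pi_1(U)$ is onto.
The conclusion follows from Theorem \ref{main}-(3), with $c=1$ and $c=n-1$.
\end{proof}

\begin{rem}
Theorem \ref{main} applies to the categories of \cite{HTb}.
Fix a closed subscheme $X\subset\bP$, a stratification of $X$ and $\mathcal E\in\mathbb Q[\mathrm{Coh}(X)]$.
Refine the stratification so that the coherent sheaves occurring in $\mathcal E$ have constant fibre dimension on the strata.
Along a curve generically inside a stratum, the length of their torsion is the order of a Fitting ideal which is trivial on this stratum.
Hence there is $(e,m)$ such that every sheaf constructible for the stratification, with log conductors bounded by $\mathcal E$, has type $(e,m)$.

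There is also a statement for perverse sheaves.
Let $c=1$ and let $\mathcal K$ be perverse on $\bP$, with cohomology sheaves of type $(e,m)$.
Assume that $Y$ avoids the finite support of $\mathcal H^0\mathcal K$.
Applying Theorem \ref{main}-(1) to $\mathcal H^{-n}\mathcal K$ for $n\geq 1$ shows that $H^{i-2}(Y,\mathcal K)(-1)\to H^i(\bP,\mathcal K)$ is bijective for $i>1$ and surjective for $i=1$.
\end{rem}

We now turn to finite fields.

\begin{prop}\label{sieve}
Let $k=\overline{\bF}_q$, let $\cJ$ be a thin ideal and let $\epsilon>0$.
There is an integer $\nu$ such that for all large $d$, the proportion of $s\in V_d^c(\bF_q)$ with $\lambda(s,\cJ)>\nu$ is at most $\epsilon$.
\end{prop}

\begin{proof}
Replacing $\cJ$ by the product of its conjugates, we may assume that it is defined over $\bF_q$.
We work over $\bF_q$, and put $r=c(N+1)$ and $\cW=V(\cJ)$.
Call a closed point of $\bA$ \emph{bad} if it is a zero of $(j^1s)^*\cJ$.

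\emph{Points of high degree.}
Following \cite[Lemma 2.6]{Poo}, we generate a uniformly distributed $s$ as
\begin{equation}\label{decoupling}
s_j=s_j^0+h_{j0}^p+\sum_{l=1}^Nu_l\,h_{jl}^p ,
\end{equation}
where the $s_j^0$ have degree $\leq d$, the $h_{jl}$ have degree $\leq(d-1)/p$, and all are chosen uniformly and independently.
Then $j^1s(u)=\Psi(u,h(u))$, where $\Psi:\bA\times\bA^r\to J$ is the homeomorphism
\[
(u,z)\mapsto\Bigl(u,\ s_j^0+z_{j0}^p+\sum_lu_lz_{jl}^p,\ \partial s_j^0/\partial u_l+z_{jl}^p\Bigr).
\]
Renumber the $h_{jl}$ and $z_{jl}$ from $1$ to $r$, and put
\[
\cW_i=\Psi^{-1}(\cW)\cap\{z_1=h_1(u),\dots,z_i=h_i(u)\}.
\]
By B\'ezout's theorem, $\cW_i$ has $d^{O(1)}$ irreducible components.
Call a component \emph{low} if it lies above a closed point of degree $\leq d/(N+1)$.
Suppose that $s^0,h_1,\dots,h_i$ are chosen, and let $\Gamma$ be a component of $\cW_i$ which is not low.
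The $h_{i+1}$ such that $z_{i+1}=h_{i+1}(u)$ on $\Gamma$ lie in a single coset of the space of polynomials vanishing on the image of $\Gamma$ in $\bA$.
This image contains a closed point of degree $>d/(N+1)$.
By \cite[Lemma 2.5]{Poo}, the coset has probability at most $q^{-\min((d-1)/p,\ d/(N+1))}$.
Hence, with probability $1-o(1)$, every component of every $\cW_i$ is either low or of codimension $>N+i$.
For $i=r$, this says that all bad points have degree $\leq d/(N+1)$.

\emph{Points of medium degree.}
At a point of degree $\delta\leq d/(N+1)$, the $1$-jet of $s$ is uniformly distributed \cite[Lemma 2.1]{Poo}.
The expected number of bad points of degree $\delta$ is thus at most $|\cW(\bF_{q^\delta})|\,q^{-r\delta}=O(q^{-\delta})$.
So there is $\delta_0$, independent of $d$, such that for large $d$ all bad points have degree $\leq\delta_0$ with probability $\geq 1-\epsilon/2$.

\emph{Multiplicities at points of low degree.}
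Let $P$ be one of the finitely many points of degree $\leq\delta_0$.
Whether $(j^1s)^*\cJ$ has colength $\geq\mu$ at $P$ depends only on $s$ modulo $\fm_P^{\mu+1}$.
For large $d$, the probability of this event is thus the Haar measure of the corresponding subset of $\widehat\cO_P^{\,c}$.
As $\mu\to\infty$, this measure decreases to that of the set where the colength is infinite.
It remains to show that the latter is zero.

Use \eqref{decoupling} again, with $s^0$ and the $h_i$ Haar-random in $\widehat\cO_P$, and define the $\cW_i$ inside $\Spec\widehat\cO_P[z]$.
By flatness, $\cW_0$ has codimension $>N$.
Let $\Gamma$ be a component of $\cW_i$ not lying above the closed point.
The $h_{i+1}$ equal to $z_{i+1}$ on $\Gamma$ lie in a coset of a non-maximal prime ideal of $\widehat\cO_P$, which has measure zero.
Hence, almost surely, the components of $\cW_r$ not lying above the closed point have codimension $>N+r=\dim\widehat\cO_P[z]$.
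There are thus none, and the colength is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $\Omega_d$ be the set of $s\in V_d^c(\bF_q)$ with $\nu_S(s)\leq d/4$ for every cell $S$ of $\Sigma$.
Only finitely many thin ideals are involved, so that the proportion of $\Omega_d$ tends to $1$ by Proposition \ref{sieve}.
The conclusion follows from Theorem \ref{criterion}, with $a=2a_2$.
\end{proof}

\begin{thebibliography}{SGA4h}

\bibitem[Art69]{Artin} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem[SGA4]{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, tome 3, Lecture Notes in Math. \textbf{305} (1973).

\bibitem[Bei16]{Bei} A. Beilinson, \emph{Constructible sheaves are holonomic}, Selecta Math. \textbf{22} (2016).

\bibitem[BBD82]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

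\bibitem[Ben11]{Ben} O. Benoist, \emph{Le th\'eor\`eme de Bertini en famille}, Bull. Soc. Math. France \textbf{139} (2011).

\bibitem[CP16]{CP} F. Charles and B. Poonen, \emph{Bertini irreducibility theorems over finite fields}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem[SGA4h]{SGA} P. Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. \textbf{569} (1977).

\bibitem[DS84]{DS} L. van den Dries and K. Schmidt, \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. \textbf{76} (1984).

\bibitem[Dri12]{Dri} V. Drinfeld, \emph{On a conjecture of Deligne}, Moscow Math. J. \textbf{12} (2012).

\bibitem[EK16]{EK} H. Esnault and L. Kindler, \emph{Lefschetz theorems for tamely ramified coverings}, Proc. Amer. Math. Soc. \textbf{144} (2016).

\bibitem[ES21]{ES} H. Esnault and V. Srinivas, \emph{Bounding ramification by covers and curves}, Proc. Sympos. Pure Math. \textbf{104} (2021).

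\bibitem[GM88]{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[HL85]{HL} H. Hamm and L\^e D. T., \emph{Lefschetz theorems on quasi-projective varieties}, Bull. Soc. Math. France \textbf{113} (1985).

\bibitem[HT25a]{HT} H. Hu and J.-B. Teyssier, \emph{Characteristic cycle and wild Lefschetz theorems}, preprint, 2025.

\bibitem[HT25b]{HTb} H. Hu and J.-B. Teyssier, \emph{Bounding ramification with coherent sheaves}, arXiv:2502.11055.

\bibitem[Kat93]{Katz} N. Katz, \emph{Affine cohomological transforms, perversity, and monodromy}, J. Amer. Math. Soc. \textbf{6} (1993).

\bibitem[KS14]{KS} M. Kerz and S. Saito, \emph{Lefschetz theorem for abelian fundamental group with modulus}, Algebra Number Theory \textbf{8} (2014).

\bibitem[Kis99]{Kisin} M. Kisin, \emph{Local constancy in $p$-adic families of Galois representations}, Math. Z. \textbf{230} (1999).

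\bibitem[Lin16]{Lin} N. Lindner, \emph{Hypersurfaces with defect}, arXiv:1610.04077.

\bibitem[Poo04]{Poo} B. Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. \textbf{160} (2004).

\bibitem[Sai09]{Sai09} T. Saito, \emph{Wild ramification and the characteristic cycle of an $\ell$-adic sheaf}, J. Inst. Math. Jussieu \textbf{8} (2009).

\bibitem[Sai17]{Sai17} T. Saito, \emph{The characteristic cycle and the singular support of a constructible sheaf}, Invent. Math. \textbf{207} (2017).

\bibitem[Ser68]{Serre} J.-P. Serre, \emph{Corps locaux}, Hermann, 1968.

\bibitem[Tib02]{Tib} M. Tib\u ar, \emph{Connectivity via nongeneric pencils}, Internat. J. Math. \textbf{13} (2002).

\bibitem[Tou72]{Tou} J.-C. Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.

\end{thebibliography}
\end{document}
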